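\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,fullpage}
\usepackage[colorlinks,citecolor=blue,linkcolor=magenta]{hyperref}
\usepackage[nameinlink,noabbrev,capitalize]{cleveref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{question}{Question}
\newtheorem{remark}{Remark}
\crefname{question}{Question}{Questions}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathsf{PP}}
\newcommand{\Ppoly}{\mathsf{P/poly}}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\clip}{clip}

\title{Yao's XOR Lemma Needs Its Size Loss}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose a function has correlation at most $\rho$ with circuits of size $s$. Yao's XOR lemma says that the XOR of $k$ copies has correlation about $\rho^k$, but only with circuits of size $s'\ll s$. Whether this loss is real was asked by Impagliazzo [FOCS 1995], and again by Blanc, Hayderi, Koch, and Tan [FOCS 2024] after they settled the same question for the hardcore lemma.

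We prove, for general circuits and with no assumptions, that a polynomial loss is necessary. For every $k$ and $\eps$, there are functions and input distributions for which the XOR of $k$ copies still has correlation $\rho^{1+\eps}$ with circuits of size $\rho^{\Omega(1)}s\log s$. For two copies, we determine the optimal loss up to logarithmic factors. Assuming that discrete logarithms are hard, we also give a predicate for which the correlation stays above a fixed negligible function for every polynomial number of copies. We show that proving this last statement unconditionally would give $\PP\not\subset\Ppoly$.
\end{abstract}

\section{Introduction}

Let $f:\{0,1\}^n\to\{\pm1\}$ be a function that small circuits cannot predict well on inputs from a distribution $H$. How much harder is it to predict the XOR of $k$ independent copies, $f^{\oplus k}(x_1,\dots,x_k)\coloneqq f(x_1)\cdots f(x_k)$? We measure hardness by the correlation
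\[
\Cor_s(f,H)\coloneqq\max_{C\text{ of size}\le s}\ \E_{x\sim H}[C(x)f(x)].
\]
If one copy can be predicted with correlation $\rho$, then predicting each copy separately gives $\rho^k$. Yao's XOR lemma says that little more is possible, provided that we pass to much smaller circuits. (A proof of the following form is in \Cref{app:upper}.)

\begin{theorem}[\cite{Yao82,Lev87,GNW95}]
\label{thm:yao}
Let $\gamma\in(0,1)$. If $\Cor_s(f,H)\le\rho$, then
\[
\Cor_{s'}(f^{\oplus k},H^k)\le\rho^k+\gamma\qquad\text{for } s'=\Omega(\gamma^2s/k^2).
\]
\end{theorem}

This is the basic tool of hardness amplification, and its applications in pseudorandomness and cryptography inherit the loss from $s$ to $s'$. The loss looks unnatural, since $f^{\oplus k}$ is supposed to be the harder function. Impagliazzo \cite{Imp95} asked: ``Why in all Yao-style arguments is there a trade-off between resources and probability, rather than a real increase in the hardness in the problem?''

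\begin{question}
\label{q:main}
Must the circuit size in the XOR lemma shrink by a factor polynomial in $\gamma$, whatever the method of proof?
\end{question}

For Impagliazzo's hardcore lemma, the corresponding question was answered by Blanc, Hayderi, Koch, and Tan \cite{BHKT24}, and in a wider range of parameters by Kumar \cite{Kum25}. The hardcore lemma is only one route to the XOR lemma, so these results do not bear on \Cref{q:main}. An analogue for the XOR lemma is described in \cite{BHKT24} as a well-known challenge.

Three kinds of results are known. First, black-box reductions must lose in size \cite{SV10,AS14,GSV18}; this restricts proofs, but exhibits no function. Second, there are conditional counterexamples to the ``dream'' version of hardness amplification, in which the error becomes exponentially small at only polynomial cost. Dodis, Jain, Moran, and Wichs \cite{DJMW12} gave these for direct products. Badrinarayanan, Ishai, Khurana, Sahai, and Wichs \cite{BIKSW22} gave them for XOR, using either ideal obfuscation, or public-coin differing-inputs obfuscation with a nonstandard hashing assumption. Third, and closest to this work, Viola \cite{Vio26} recently refuted the dream XOR lemma as stated in \cite{GNW95}. He also improved the positive result, showing that two copies have correlation about $\rho^2$ with circuits of size about $\rho^2s$.\footnote{Our account of \cite{Vio26} rests on its abstract, its opening, and its author's summary. We make no quantitative comparison with the counterexample there, and claim no novelty for the failure of the dream XOR lemma as such.}

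We answer \Cref{q:main} affirmatively. Our main theorem says that without a polynomial loss in size, the XOR of any fixed number of copies may give essentially \emph{no amplification at all}. Here and below, a set $H$ also stands for the uniform distribution on it.

\begin{theorem}
\label{thm:main}
For every $k\ge2$ and $\eps\in(0,1)$ there is $c>0$ such that the following holds. For all small enough $\rho>0$ and all $s\ge1/\rho$, there are $n$, a function $f:\{0,1\}^n\to\{\pm1\}$, and a set $H\subset\{0,1\}^n$ such that
\begin{itemize}
\item $\Cor_s(f,H)\le\rho$, and
\item $\Cor_{s'}(f^{\oplus k},H^k)\ge\rho^{1+\eps}$ for $s'=\rho^c s\log s$.
\end{itemize}
\end{theorem}

For example, if $s=\rho^{-100}$, then a thousand copies need not reduce the correlation even to $\rho^{1.01}$, and this remains so against polynomially smaller circuits. As $s$ may be any large power of $1/\rho$, the loss is multiplicative: it cannot be replaced by an additive term $\mathrm{poly}(1/\gamma)$. The construction also works for $s^{\Omega(1)}$ copies and for direct products (\Cref{rem:growing,rem:dp}). It differs from the counterexamples of Shaltiel \cite{Sha03}, where the circuit for many copies is allowed to be \emph{larger} than $s$.

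For two copies we obtain the right exponent.

\begin{theorem}
\label{thm:two}
Let $0<\gamma\le\rho\le\frac16$, and let $s\ge\log(1/\gamma)$ be large enough. There are $f$ and a set $H$ such that
\begin{itemize}
\item $\Cor_s(f,H)\le\rho$, and
\item $\Cor_{s'}(f^{\oplus2},H^2)\ge\gamma$ for $s'=O\big((\gamma/\rho)^2s\log s+\log(1/\gamma)\big)$.
\end{itemize}
If $320\,s\log s\le(\rho/\gamma)^2$, then $H$ is all of $\{0,1\}^n$, and $n=2\log(1/\gamma)+O(1)$.
\end{theorem}

Taking $\gamma$ to be a large constant times $\rho^2$ shows that Viola's loss $s\to\rho^2s$ is optimal up to logarithmic factors. More generally, whenever $4\rho^2\le\gamma\le\rho$, circuits of size $\Omega((\gamma/\rho)^2s/\log(1/\gamma))$ have correlation at most $\gamma$ with $f^{\oplus2}$ (\Cref{app:upper}). So the entire trade-off is determined up to such factors. Over the uniform distribution, the theorem gives a function with correlation at most $2^{-n/2+o(n)}$ with circuits of size $2^{\sqrt n}$, whose two-fold XOR has correlation $\Omega(2^{-n/2})$ with a circuit of size $O(n)$.

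The functions above are very hard to begin with. A polynomial loss is also necessary for mildly hard functions.

\begin{theorem}
\label{thm:mild}
Fix $\delta\in(0,\frac12)$ and $k\ge2$. For all small enough $\gamma>0$ and all $s\ge\log(1/\gamma)$, there are $f$ and a set $H$ such that
\begin{itemize}
\item $\Cor_s(f,H)\le1-2\delta$, and
\item $\Cor_{s'}(f^{\oplus k},H^k)\ge(1-2\delta)^k+\gamma$ for $s'=O_{\delta,k}\big(\sqrt\gamma\,s\log s+\log(1/\gamma)\big)$.
\end{itemize}
If $\sqrt\gamma\,s\log s$ is at most a small constant depending on $\delta$ and $k$, then $H$ is the whole cube.
\end{theorem}

This leaves the regime $k\gg\log(1/\gamma)$, where one hopes that enough copies will eventually push the correlation down to $2^{-\Omega(k)}$. We rule this out under a standard assumption, with no obfuscation.

\begin{theorem}
\label{thm:dlog}
Let $G=\langle g\rangle$ have odd prime order $p$. Suppose its elements have unique $n$-bit encodings, where $n\ge12$, and can be multiplied by a circuit of size $M\ge n$. For $2\le K\le p/2$, put
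\[
f(g^a)\coloneqq(-1)^a\quad(0\le a<p),\qquad H\coloneqq\{g^a:0\le a<2\lfloor p/(2K)\rfloor\}.
\]
\begin{itemize}
\item If $\Cor_s(f,H)\ge\rho>0$, then a circuit of size $(s+M)(K/\rho)^2n^{O(1)}$ computes all discrete logarithms in $G$.
\item For every $k\le K$, we have $\Cor_{O(kM)}(f^{\oplus k},H^k)\ge2^{-n/2}$.
\end{itemize}
\end{theorem}

Suppose that $M=n^{O(1)}$ and that discrete logarithms have circuit complexity $S=n^{\omega(1)}$. Choose $K=s=1/\rho=\lfloor S^{1/6}\rfloor$. Then $f$ has negligible correlation with all polynomial-size circuits, yet no polynomial number of copies brings the correlation below $2^{-n/2}$. If $S=2^{\Omega(n)}$, as is conjectured for suitable elliptic curves, then with $\gamma=2^{-n/2}$ the size drops from $\gamma^{-\Omega(1)}$ to $k\cdot\mathrm{polylog}(1/\gamma)$. Our last theorem shows that such an example requires an assumption, or else a breakthrough.

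\begin{theorem}
\label{thm:barrier}
If $\PP\subset\Ppoly$, then there is a constant $A$ such that for all $f:\{0,1\}^n\to\{\pm1\}$, all distributions $H$, and all $s\ge1$, $k\ge2$, and $\eta\in(0,1)$,
\[
\Cor_s(f^{\oplus k},H^k)\le\big(\Cor_{(snk/\eta)^A}(f,H)+\eta\big)^k.
\]
\end{theorem}

Some questions remain open. The exponent $c$ in \Cref{thm:main} is small, and we do not show that the exponent $2$ in \Cref{thm:yao} is optimal. The set $H$ in \Cref{thm:main} is sparse and nonexplicit, and our method does not extend to the uniform distribution (\Cref{rem:johnson}). Finally, because of the factor $\log s$, our unconditional theorems say nothing when $\rho$ and $\gamma$ are fixed and $s\to\infty$.

\subsection{Proof Overview}

As in \cite{BHKT24,Kum25}, our circuit lower bounds come from counting, so $f$ must contain more information than a circuit of size $s$ can store. But then how can an even smaller circuit say anything about $f^{\oplus k}$? Our circuits for $f^{\oplus k}$ store nothing about $f$. They exploit relations between the copies.

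\subsubsection{Overview of \Cref{thm:main}}

Pick secret random matrices $P_1,\dots,P_k\in\F_2^{\ell\times m}$. An input has a type $j\in[k]$ and a random point $r\in\F_2^m$, and it asks for a random parity of $P_jr$. It also carries a hint, namely the vectors $P_ir$ for all $i\ne j$. The hint is independent of $P_j$, so it is useless for the input that carries it. A circuit that stores only a small fraction of $P_j$ therefore has correlation not much more than $2^{-m}$.

Now take $k$ inputs, one of each type. With probability $2^{-m}$ their points sum to zero. In that case $P_jr_j=\sum_{i\ne j}P_jr_i$, so the hints answer \emph{every} question. A single coincidence pays for all $k$ copies. Reading the hints takes about $k^2\ell$ gates, while a matrix holds $m\ell$ bits.

This gap is only about $m\approx\log(1/\rho)$. To make it $2^{\Omega(m)}$, we replace the matrices by polynomial maps of degree $\Theta(m)$. The hints then come from a way of dividing monomials among players that is familiar from simultaneous-message protocols and private information retrieval \cite{BGKL03,BIK05}.

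\subsubsection{Overview of the Other Theorems}

For two copies we use Aaronson's forrelated pairs \cite{Aar10}. These are two tables $A,B$ of $N$ signs, each uniformly random on its own, such that $A(u)B(v)$ has correlation $\Omega(1/\sqrt N)$ with $(-1)^{\langle u,v\rangle}$. To reach large $s$, we take an $L\times L$ array of independent pairs. Each input carries its label encrypted under a whole row or column of the array, and any row meets any column. For \Cref{thm:mild} we add a small bias to the labels, which makes partial knowledge of the tables nearly worthless for one copy.

For \Cref{thm:dlog}, multiplying the inputs adds their exponents without wraparound. Hence $f^{\oplus k}$ is a function of a single $n$-bit string, and every such function has correlation $2^{-n/2}$ with a linear-size circuit \cite{ACR97,Kum25}. For \Cref{thm:barrier}, we run Levin's proof with all combinations of a few samples per coordinate. This makes the sampling error multiplicative, at the price of an exponentially long sum.

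\section{Preliminaries}

Logarithms are base $2$, and $\binom{N}{\le x}\coloneqq\sum_{i\le x}\binom Ni$. This is at most $(eN/x)^x$ for real $0<x\le N$. A polynomial map $\F_2^m\to\F_2^\ell$ has degree at most $d$ if each of its coordinates does. Circuits use arbitrary gates of fan-in two, and size is the number of gates. Bits and signs are identified by $b\mapsto(-1)^b$. Fixing inputs or negating the output does not increase size. For $s\ge64$ and $n\le s^2$, the number of functions on $n$ bits with circuits of size at most $s$ is at most
\begin{equation}
\label{eq:count}
(16(n+s)^2)^s\le s^{5s}.
\end{equation}

Hoeffding's inequality states that for independent $X_i\in[-c_i,c_i]$ and $v>0$,
\[
\Pr\Big[\sum_i(X_i-\E X_i)\ge v\Big]\le\exp\Big(-\frac{v^2}{2\sum_ic_i^2}\Big).
\]
We also use its maximal form: if each of $Z_1,\dots,Z_J$ is an average of $T$ independent variables in $[-w,w]$, then
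\begin{equation}
\label{eq:max}
\E\max_j|Z_j-\E Z_j|\le w\sqrt{2\ln(2J)/T}.
\end{equation}
Let $\clip_w(v)$ be the point of $[-w,w]$ nearest to $v$, and let $\sgn(0)\coloneqq1$. Then
\begin{equation}
\label{eq:clip}
\clip_w(v)=w\cdot\E_{\theta\sim[-w,w]}[\sgn(v-\theta)].
\end{equation}

The next result is used only for \Cref{thm:dlog}. It is the case $\gamma=28\cdot2^{-n/2}$ of \cite[Theorem 4]{Kum25}, which extends a theorem of Andreev, Clementi, and Rolim.

\begin{theorem}[\cite{ACR97,Kum25}]
\label{thm:acr}
For $n\ge12$, every $f:\{0,1\}^n\to\{\pm1\}$ and every distribution $H$ satisfy $\Cor_{O(n)}(f,H)\ge2^{-n/2}$.
\end{theorem}

\section{Necessity of the Size Loss}

We start with two facts about polynomials. The first, following \cite{BGKL03,BIK05}, provides the hints.

\begin{lemma}
\label{lem:split}
Let $P:\F_2^m\to\F_2^\ell$ have degree at most $d$, and let $\emptyset\ne J\subset[k]$. There are polynomial maps $Q_{i,r}:\F_2^{km}\to\F_2^\ell$ of degree at most $d(1-1/k)$, indexed by $i\in J$ and $r\in\F_2^m$, such that for all $r_1,\dots,r_k\in\F_2^m$,
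\[
P\Big(\sum_{i\in J}r_i\Big)=\sum_{i\in J}Q_{i,r_i}(r_1,\dots,r_k).
\]
\end{lemma}

\begin{proof}
Expand the left side into monomials in the blocks of variables $r_i$, $i\in J$. Every monomial has at least a $1/k$ fraction of its variables in some block $i\in J$; assign it to one such $i$. Let $Q_{i,r}$ be the sum of the terms assigned to $i$, with $r$ substituted for block $i$.
\end{proof}

Call $I\subset\F_2^m$ \emph{$d$-free} if every function $I\to\F_2$ extends to a polynomial of degree at most $d$. On such a set, the values of a uniformly random polynomial of degree at most $d$ are uniform and independent. The second fact is a weak form of a rank bound of Keevash and Sudakov \cite{KS05}.

\begin{lemma}
\label{lem:free}
Let $a\ge1$ be an integer. Every $B\subset\F_2^m$ with $|B|\ge4^a$ contains a $d$-free set of size $\binom a{\le d}$.
\end{lemma}

\begin{proof}
Let $\pi:\F_2^m\to\F_2^a$ be a random affine map. For fixed $v$, the size of $B\cap\pi^{-1}(v)$ has mean at least $2^a$. By pairwise independence, its variance is less than its mean. By Chebyshev's inequality it is zero with probability less than $2^{-a}$, so some $\pi$ maps $B$ onto $\F_2^a$.

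Let $I$ contain one preimage in $B$ of each $v$ of Hamming weight at most $d$. The values of the multilinear monomials of degree at most $d$ at these $v$ form a triangular matrix with unit diagonal. Hence every function on $I$ equals $q\circ\pi$ for some $q$ of degree at most $d$.
\end{proof}

The next lemma contains the construction.

\begin{lemma}
\label{lem:main}
Let $k\ge2$, $1\le d\le a$, $m\ge2a+1$, $\ell\ge6m$, and $s\ge64$ be integers. Put
\[
D\coloneqq\binom a{\le d},\qquad W\coloneqq\binom{km}{\le d(1-1/k)},
\]
and suppose that $\ell D\ge12s\log s$ and $3kW\ell\le s^2$. Then there are $f$ and a set $H$ with
\[
\Cor_s(f,H)\le2^{2a+1-m}\qquad\text{and}\qquad\Cor_{O(k^2W\ell)}(f^{\oplus k},H^k)\ge k^{-k}2^{-m}.
\]
\end{lemma}

\begin{proof}
Choose independent, uniformly random polynomial maps $P_1,\dots,P_k:\F_2^m\to\F_2^\ell$ of degree at most $d$. Apply \Cref{lem:split} to $P_j$ and $J=[k]\setminus\{j\}$, and call the resulting maps $Q^j_{i,r}$. They depend only on $P_j$, and each is specified by $W$ coefficients in $\F_2^\ell$. Let the hint $z_i(r)$ list the coefficients of $Q^j_{i,r}$ for all $j\ne i$. Note that \emph{$z_i(\cdot)$ does not depend on $P_i$}. Define
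\[
H\coloneqq\{(i,r,u,z_i(r)):i\in[k],\ r\in\F_2^m,\ u\in\F_2^\ell\},\qquad f(i,r,u,z)\coloneqq(-1)^{\langle u,P_i(r)\rangle},
\]
extending $f$ arbitrarily to any remaining strings. Under $H$, the fields $i,r,u$ are uniform and independent. The input length is $n=\lceil\log k\rceil+m+\ell+(k-1)W\ell\le3kW\ell\le s^2$.

\medskip\noindent\emph{The XOR is easy.}
Write the $t$th input as $(i_t,r_t,u_t,z_{i_t}(r_t))$. Let $\mathcal A$ be the event that $i_t=t$ for all $t$ and $r_1+\dots+r_k=0$. It has probability $k^{-k}2^{-m}$. On $\mathcal A$, for every $j$,
\[
P_j(r_j)=P_j\Big(\sum_{i\ne j}r_i\Big)=\sum_{i\ne j}Q^j_{i,r_i}(r_1,\dots,r_k),
\]
and the coefficients on the right appear at fixed positions of the input. Our circuit tests $\mathcal A$. If $\mathcal A$ holds, it computes each $P_j(r_j)$ by this formula and outputs $f^{\oplus k}$. Otherwise it outputs $1$.

The test takes $O(k\log k+km)$ gates. The monomials take $O(W)$ gates in total, each of the $k(k-1)$ evaluations takes $O(W\ell)$, and the inner products take $O(k\ell)$. So the size is $O(k^2W\ell)$. For any fixed types and points, the average of $f^{\oplus k}$ over $u_1,\dots,u_k$ is $0$ or $1$. Thus the complement of $\mathcal A$ contributes nonnegatively, and the correlation is at least $\Pr[\mathcal A]$. This holds for every choice of the maps $P_j$.

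\medskip\noindent\emph{One copy is hard.}
Let $\rho\coloneqq2^{2a+1-m}$. Fix a circuit $C$ of size at most $s$ and a type $i$, and condition on $(P_j)_{j\ne i}$. This fixes the functions $h_r(u)\coloneqq C(i,r,u,z_i(r))$, while $P_i$ remains uniform. The correlation of $C$ with $f$ on inputs of type $i$ is
\[
\E_r\big[\widehat{h_r}(P_i(r))\big],\qquad\text{where }\widehat{h_r}(v)\coloneqq\E_u\big[h_r(u)(-1)^{\langle u,v\rangle}\big].
\]
Let $\Lambda_r\coloneqq\{v:\widehat{h_r}(v)\ge\rho/2\}$. By Parseval's identity, $|\Lambda_r|\le4/\rho^2\le4^m$.

Suppose the correlation exceeds $\rho$. Then $P_i(r)\in\Lambda_r$ for at least $(\rho/2)2^m=4^a$ points $r$. By \Cref{lem:free}, this holds at all points of some $d$-free set of size $D$. There are at most $2^{mD}$ such sets, and on each of them the values of $P_i$ are independent and uniform in $\F_2^\ell$. So the correlation exceeds $\rho$ with probability at most
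\[
2^{mD}\big(4^m2^{-\ell}\big)^D\le2^{-\ell D/2}\le s^{-6s}.
\]
The bound persists when we remove the conditioning. By \eqref{eq:count}, the probability that the correlation exceeds $\rho$ for some $C$ and $i$ is at most $ks^{-s}<1$. Fix $P_1,\dots,P_k$ for which it never does, and average over $i$.
\end{proof}

It remains to choose parameters for which $D$ is much larger than $W$.

\begin{proof}[Proof of \Cref{thm:main}]
We may take $s$ to be an integer. Let $\lambda\coloneqq\log(1/\rho)$, which is large in terms of $k$ and $\eps$, and let $\beta\coloneqq(\eps/(88k))^k$. Set
\[
a\coloneqq\lfloor\eps\lambda/3\rfloor,\qquad m\coloneqq\lceil\lambda\rceil+2a+1,\qquad d\coloneqq\lfloor\beta\lambda\rfloor,\qquad\ell\coloneqq\lceil12s\log s/D\rceil.
\]
Then $1\le d\le a$, $a\ge\eps\lambda/4$, and $m\le2\lambda$. Also
\begin{equation}
\label{eq:corrs}
2^{2a+1-m}\le\rho\qquad\text{and}\qquad k^{-k}2^{-m}\ge\tfrac14k^{-k}\rho^{1+2\eps/3}\ge\rho^{1+\eps}.
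\end{equation}
Since $D\le2^a\le\rho^{-1/3}$ and $s\ge1/\rho$, we have $6m\le\ell\le24s\log s/D$. Next, using $d(1-1/k)\ge d/2$,
\[
D\ge\Big(\frac ad\Big)^d\ge\Big(\frac\eps4\Big)^d\Big(\frac\lambda d\Big)^d,\qquad
W\le\Big(\frac{4ek\lambda}d\Big)^{d(1-1/k)}\le(11k)^d\Big(\frac\lambda d\Big)^{d(1-1/k)}.
\]
As $(\lambda/d)^{1/k}\ge88k/\eps$, it follows that $D/W\ge2^d\ge\rho^{-\beta}/2$. Therefore $W\ell\le48\rho^\beta s\log s$. For small $\rho$, this gives $3kW\ell\le s^2$, and makes the size $O(k^2W\ell)$ at most $\rho^{\beta/2}s\log s$. \Cref{lem:main} now proves the theorem with $c=\beta/2$.
\end{proof}

\begin{remark}
\label{rem:growing}
The number of copies can grow polynomially. Fix $\eps$, and let $\rho=2^{-\sqrt s}$ and $2\le k\le s^{1/5}$. Use the same formulas for $a,m,\ell$, but take $d=1$. Then $W=1$, $D=a+1$, and $\ell=\Theta_\eps(\sqrt s\log s)$. For large $s$, the hypotheses of \Cref{lem:main} hold, and so does \eqref{eq:corrs} because $k\log k=o(\lambda)$. Hence $\Cor_s(f,H)\le\rho$, while $f^{\oplus k}$ has correlation at least $\rho^{1+\eps}$ with a circuit of size $O_\eps(s^{0.9}\log s)$.
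\end{remark}

\begin{remark}
\label{rem:dp}
The direct product theorem needs a polynomial loss too. Drop $u$ from the input, and let $F(i,r,z)\coloneqq P_i(r)$. If a circuit $F'$ computes $F$ with probability $q$, then $(-1)^{\langle u,F'\rangle}$ has correlation exactly $q$ with $f$. So, with the parameters of \Cref{thm:main}, circuits of size $s/2$ compute one copy of $F$ with probability at most $\rho$. Yet a circuit of size $\rho^cs\log s$ computes all $k$ copies with probability at least $\rho^{1+\eps}$.
\end{remark}

\begin{remark}
\label{rem:johnson}
It matters that $H$ depends on $f$. Over a fixed distribution, suppose that $f_1,\dots,f_J$ have pairwise correlations in $[-\rho,\rho]$, and that each $f_j^{\oplus k}$ has correlation at least $\gamma$ with the same circuit. Cauchy--Schwarz gives the Johnson-type bound $\gamma^2\le1/J+\rho^k$. So once $\gamma^2\ge2\rho^k$, one circuit serves at most $2/\gamma^2$ such functions, too few for our counting argument.
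\end{remark}

\section{Tightness for Two Copies, and Mildly Hard Functions}

\Cref{thm:two,thm:mild} use the same random construction.

\begin{lemma}
\label{lem:forr}
Let $N=2^m\ge2$ and $L\ge1$ be powers of two, and let $n=1+\log L+m+L$. For $x\in\{0,1\}^n$, call its first bit its \emph{side}, and let $\bar x$ be $x$ with the last $L$ bits flipped. There are a circuit $C_0$ of size $O(L+m)$ and a random pair $(f,H)$ with the following properties.
\begin{enumerate}
\item The part $H_\sigma$ of $H$ on side $\sigma$ consists of $LN$ pairs $\{x,\bar x\}$, and $f(\bar x)=-f(x)$. Conditioned on $H_\sigma$, the values of $f$ on distinct pairs in $H_\sigma$ are uniform and independent.
\item If $x,x'$ are on the same side, then $C_0(x,x')=1$. Otherwise $C_0(\bar x,x')=C_0(x,\bar x')=-C_0(x,x')$.
\item With probability more than $1/4$, we have $\E_{x,x'\sim H}[C_0(x,x')f(x)f(x')]\ge1/(4\sqrt N)$.
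\end{enumerate}
If $L=1$, then $H=\{0,1\}^n$.
\end{lemma}

\begin{proof}
We recall the forrelated distribution of \cite{Aar10}. Let $(X_u)_{u\in\F_2^m}$ be independent standard Gaussians, and let $Y_v\coloneqq N^{-1/2}\sum_u(-1)^{\langle u,v\rangle}X_u$. The $Y_v$ are also independent standard Gaussians. So each of $A(u)\coloneqq\sgn X_u$ and $B(v)\coloneqq\sgn Y_v$ is a uniformly random table. Put
\[
\Phi(A,B)\coloneqq\sqrt N\cdot\E_{u,v}\big[A(u)B(v)(-1)^{\langle u,v\rangle}\big].
\]
The Hadamard matrix has operator norm $\sqrt N$, so $\Phi\le1$. The signs of two jointly Gaussian standard variables with covariance $t$ have correlation $\frac2\pi\arcsin t$. Hence $\E\Phi=\frac2\pi\sqrt N\arcsin(1/\sqrt N)\ge\frac2\pi$.

Draw independent copies $(A_{pq},B_{pq})$ for $p,q\in[L]$, and define
\begin{align*}
H_0&\coloneqq\big\{\big(0,p,u,(\tau A_{pq}(u))_{q\in[L]}\big):p\in[L],\ u\in\F_2^m,\ \tau=\pm1\big\},\\
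H_1&\coloneqq\big\{\big(1,q,v,(\tau B_{pq}(v))_{p\in[L]}\big):q\in[L],\ v\in\F_2^m,\ \tau=\pm1\big\}.
\end{align*}
In both cases, the value of $f$ is $\tau$. When $L=1$, these sets cover the cube. The $LN$ vectors $(A_{pq}(u))_q$ are independent and uniform in $\{\pm1\}^L$. The set $H_0$ reveals each of them exactly up to sign, and $f$ records the signs. The same holds for $H_1$, which proves the first property.

On inputs $(0,p,u,z)$ and $(1,q,v,z')$, in either order, let $C_0$ output $z_qz'_p(-1)^{\langle u,v\rangle}$. On inputs from the same side, let it output $1$. Selecting one of $L$ bits takes $O(L)$ gates, so $C_0$ has size $O(L+m)$. It has the second property by definition.

Inputs from the same side contribute zero to the correlation, because $f$ is balanced on each side. The correlation is therefore $\bar\Phi/(2\sqrt N)$, where $\bar\Phi$ is the average of $\Phi(A_{pq},B_{pq})$ over $p,q$. Since $\bar\Phi\le1$ and $\E\bar\Phi\ge2/\pi$, we get $\Pr[\bar\Phi\ge\frac12]\ge\frac4\pi-1>\frac14$.
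\end{proof}

\begin{proof}[Proof of \Cref{thm:two}]
Let $N$ be the largest power of two that is at most $1/(16\gamma^2)$. Thus $N\ge2$ and $N>1/(32\gamma^2)$. Let $L\ge1$ be the least power of two with $\rho^2LN\ge10s\log s$. Then
\[
L\le\max\{1,\ 640(\gamma/\rho)^2s\log s\},
\]
and $L=1$ if $320s\log s\le(\rho/\gamma)^2$. Draw $(f,H)$ from \Cref{lem:forr}. The circuit $C_0$ has the required size, and with probability more than $1/4$ it has correlation at least $\gamma$ with $f^{\oplus2}$.

Fix a circuit $C$ and a side $\sigma$, and condition on $H_\sigma$. The correlation of $C$ with $f$ over $H_\sigma$ is the average of the $LN$ terms $f(x)(C(x)-C(\bar x))/2$, one for each pair. These are independent, have mean zero, and lie in $[-1,1]$. So the correlation exceeds $\rho$ with probability at most $\exp(-\rho^2LN/2)\le s^{-7s}$. Our hypotheses give $n\le s^2$. By \eqref{eq:count}, $\Cor_s(f,H)>\rho$ has probability at most $2s^{-2s}<1/4$. Some outcome therefore satisfies both items.
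\end{proof}

\begin{proof}[Proof of \Cref{thm:mild}]
Constants in this proof may depend on $\delta$ and $k$. Set
\[
\rho\coloneqq1-2\delta,\quad\theta\coloneqq2^{-\lceil\log(1/\delta)\rceil},\quad\xi\coloneqq\frac\gamma{3k},\quad\gamma_0\coloneqq\frac{16\gamma}{\theta^2(\rho/2)^{k-2}},\quad\mu\coloneqq\frac{\sqrt{\gamma_0}}2.
\]
Let $N$ be the largest power of two that is at most $1/(16\gamma_0^2)$. Let $L\ge1$ be the least power of two with $\mu\xi LN\ge s\log s$. Since $\mu\xi N=\Theta(\gamma^{-1/2})$, we have $L=O(1+\sqrt\gamma\,s\log s)$, and $L=1$ under the last hypothesis of the theorem. Draw $(g,H')$ from \Cref{lem:forr}.

Let $H$ consist of all triples $(o,x,y)$ with $o\in\{0,1\}^{\log(1/\theta)}$, $x\in H'$, and $y\in\{0,1\}^w$, where $w\coloneqq\lceil\log(20\xi^{-2}s\log s)\rceil$. The input length is $O(s\log s)\le s^2$. We first work with the real-valued target
\[
\varphi(o,x)\coloneqq\begin{cases}\mu+g(x)/2&\text{if }o=0,\\ \alpha&\text{otherwise,}\end{cases}
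\]
where $\alpha$ is defined by $\E\varphi=\theta\mu+(1-\theta)\alpha=\rho-2\xi$. For small $\gamma$ we have $\alpha\in[0,1]$ and $|\varphi|\le1$.

\medskip\noindent\emph{One copy is hard.}
Fix a circuit $C$ of size at most $s$, and let $b(x)\coloneqq\Pr_y[C(0,x,y)=-1]$. Since $\alpha\ge0$,
\begin{equation}
\label{eq:gain}
\E_H[C\varphi]\le\rho-2\xi-\theta\,\E_{x\sim H'}\big[b(x)(2\mu+g(x))\big].
\end{equation}
Condition on one side $H'_\sigma$, and let $V\coloneqq\sum_{x\in H'_\sigma}b(x)$. The sum $\sum_{x\in H'_\sigma}b(x)g(x)$ is a combination of independent uniform signs with coefficients $b(x)-b(\bar x)$. The squares of these coefficients add up to at most $V$. If $V>0$, Hoeffding's inequality and the AM--GM inequality give
\[
\Pr\Big[\sum_{x\in H'_\sigma}b(x)g(x)<-2\mu V-2\xi LN\Big]\le\exp\Big(-\frac{(2\mu V+2\xi LN)^2}{2V}\Big)\le e^{-8\mu\xi LN}\le s^{-8s}.
\]
If $V=0$, the event is impossible. If the event occurs on neither side, then the last expectation in \eqref{eq:gain} is at least $-\xi$. By \eqref{eq:count} and \Cref{lem:forr}, we can thus fix $(g,H')$ so that $\E_H[C\varphi]\le\rho-\xi$ for all $C$ of size at most $s$, and $C_0$ has correlation at least $\gamma_0$ with $g^{\oplus2}$.

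\medskip\noindent\emph{The XOR is easier than predicted.}
Let $C_1$ output $C_0(x_1,x_2)$ if $o_1=o_2=0$, and $1$ otherwise. Its size is $O(L+\log N)$. By the first two properties in \Cref{lem:forr}, we have $\E[C_0]=\frac12$ and $\E[g]=\E[C_0\,g(x_1)]=\E[C_0\,g(x_2)]=0$. Hence
\[
\E\big[(C_0(x_1,x_2)-1)(\mu+g(x_1)/2)(\mu+g(x_2)/2)\big]\ge\frac{\gamma_0}4-\frac{\mu^2}2=\frac{\gamma_0}8.
\]
Using $\rho-2\xi\ge\rho/2$, we obtain
\[
\E\Big[C_1\prod_{i=1}^k\varphi(o_i,x_i)\Big]\ge(\rho-2\xi)^k+(\rho-2\xi)^{k-2}\theta^2\frac{\gamma_0}8\ge\rho^k-2k\xi+2\gamma.
\]

\medskip\noindent\emph{Rounding.}
Choose the signs $f(o,x,y)$ independently, with mean $\varphi(o,x)$. We require that
\begin{itemize}
\item $\E_H[Cf]\le\E_H[C\varphi]+\xi$ for each circuit $C$ of size at most $s$, and
\item $|\E_yf(o,x,y)-\varphi(o,x)|\le\xi$ for each of the $4LN/\theta=2^{O(s)}$ pairs $(o,x)$.
\end{itemize}
Each requirement fails with probability at most $2\exp(-\xi^22^w/2)\le2s^{-10s}$, so some $f$ meets them all. The first gives $\Cor_s(f,H)\le\rho$. Since $C_1$ ignores the $y_i$, the second shows that replacing $\varphi$ by $f$ changes the correlation of $C_1$ by at most $k\xi$. It remains at least $\rho^k-3k\xi+2\gamma=\rho^k+\gamma$.
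\end{proof}

\section{Arbitrarily Many Copies}

The first item of \Cref{thm:dlog} is a hardcore-bit theorem in the style of Blum and Micali \cite{BM84}. Our proof uses the Fourier viewpoint of \cite{AGS03} and the digit recovery from phase estimation \cite{Kit95}.

\begin{proof}[Proof of \Cref{thm:dlog}]
Let $B\coloneqq2\lfloor p/(2K)\rfloor$, so that $p/(2K)\le B\le p/K$. Extend $f$ arbitrarily to all $n$-bit strings.

We begin with the second item. If $k\le K$ and $0\le a_i<B$, then $a_1+\dots+a_k<p$. Hence $f^{\oplus k}(x_1,\dots,x_k)=f(x_1\cdots x_k)$ on $H^k$. Compute the group product with $(k-1)M$ gates, and apply \Cref{thm:acr} to $f$ under the distribution of this product.

For the first item we may assume $\rho\ge2^{-n}$, since otherwise a lookup table suffices. Let $C$ witness $\Cor_s(f,H)\ge\rho$. Define $h,\psi$ on $\Z_p$ by $h(a)\coloneqq C(g^a)$, and by $\psi(a)\coloneqq(-1)^a$ for $0\le a<B$ and $\psi(a)\coloneqq0$ elsewhere. Then $\E_a[h(a)\psi(a)]\ge\rho/(2K)$. Write $\omega\coloneqq e^{2\pi i/p}$ and $\widehat\psi(\xi)\coloneqq\E_a[\psi(a)\omega^{-\xi a}]$. As $B$ is even, $\widehat\psi(0)=0$. Summing a geometric series gives, for $0<\xi<p$,
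\[
|\widehat\psi(\xi)|\le\frac1{p\,|\cos(\pi\xi/p)|}\le\frac1{|p-2\xi|}.
\]
So $\sum_\xi|\widehat\psi(\xi)|\le2+\ln p\le2n$. By Plancherel's identity, some $\xi\ne0$ has $|\widehat h(\xi)|\ge\tau\coloneqq\rho/(4nK)$.

For every $a$ we have $\E_r[h(a+r)\omega^{-\xi r}]=\omega^{\xi a}\widehat h(\xi)$. By Hoeffding's inequality and a union bound over $a$, there are fixed $r_1,\dots,r_T$ with $T=O(n/\tau^2)$ such that
\[
\Big|\frac1T\sum_{t=1}^TC(g^a\cdot g^{r_t})\,\omega^{-\xi r_t}-\omega^{\xi a}\widehat h(\xi)\Big|\le\frac\tau{10}\qquad\text{for all }a.
\]
Hardwire the elements $g^{r_t}$, together with $O(n)$-bit approximations to $\omega^{-\xi r_t}$ and $\widehat h(\xi)$. We get a circuit of size $T(s+M+n^{O(1)})$ that, given $g^a$, finds $\xi a/p$ modulo $1$ to within $1/16$.

Let $\alpha\coloneqq\xi a/p$. Running this circuit on the repeated squares of $g^a$ estimates $2^j\alpha$ modulo $1$ for $j=0,\dots,n$. Suppose that $2^{j+1}\alpha$ is known to within $\eta\le1/16$. Then $2^j\alpha$ lies within $\eta/2$ of one of two antipodal points, and its own estimate tells us which. Working down from $j=n$ determines $\alpha$ modulo $1$ to within $2^{-n-4}<1/(2p)$. This gives $\xi a\bmod p$, and hence $a$. The total size is $(s+M)(K/\rho)^2n^{O(1)}$.
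\end{proof}

\begin{proof}[Proof of \Cref{thm:barrier}]
Fix a circuit $C$ of size at most $s$, and let $T\coloneqq\lceil2(nk+1)/\eta^2\rceil$. Draw independent samples $y_{i,t}\sim H$ for $i\in[k]$ and $t\in[T]$. For $0\le j\le k$, define
\[
F_j(x_1,\dots,x_j)\coloneqq\E_{t_{j+1},\dots,t_k\sim[T]}\Big[C(x_1,\dots,x_j,y_{j+1,t_{j+1}},\dots,y_{k,t_k})\prod_{i>j}f(y_{i,t_i})\Big],
\]
and let $w_j\coloneqq\max|F_j|$. Then $w_k=1$. Also $\E w_0\ge\E F_0$, which is the correlation of $C$ with $f^{\oplus k}$.

The integer $T^{k-j}F_j(x_1,\dots,x_j)$ is a sum of signs, each computable in polynomial time from $C$, the labeled samples, and $x_1,\dots,x_j$. Comparing it with a given integer is therefore a problem in $\PP$, on inputs of length $\mathrm{poly}(s,n,k,T)$. Hardwire everything except $x_j$. Under our assumption, every function
\[
x\mapsto\sgn\big(F_j(x_1,\dots,x_{j-1},x)-\theta\big)
\]
then has a circuit of size $S\coloneqq(snk/\eta)^A$, for a suitable constant $A$. Put $\rho\coloneqq\Cor_S(f,H)$.

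Condition on the samples $y_{i,t}$ with $i>j$. This fixes $F_j$ and $w_j$. By \eqref{eq:clip}, for all $x_1,\dots,x_{j-1}$,
\[
\big|\E_{x\sim H}[F_j(x_1,\dots,x_{j-1},x)f(x)]\big|\le\rho w_j.
\]
Now $F_{j-1}(x_1,\dots,x_{j-1})$ is the empirical version of this expectation on the fresh samples $y_{j,1},\dots,y_{j,T}$. Apply \eqref{eq:max} to the at most $2^{nk}$ choices of $x_1,\dots,x_{j-1}$. The conditional expectation of $w_{j-1}$ is at most
\[
\rho w_j+w_j\sqrt{2\ln(2^{nk+1})/T}\le(\rho+\eta)w_j.
\]
Hence $\E w_{j-1}\le(\rho+\eta)\E w_j$ for every $j\in[k]$, and $\E w_0\le(\rho+\eta)^k$.
\end{proof}

\appendix
\section{Positive Results: \Cref{thm:yao} and the Converse to \Cref{thm:two}}
\label{app:upper}

For completeness, we derive the two positive results quoted in the introduction. The argument is Levin's \cite{Lev87,GNW95}, and the two-copy loss of about $\rho^2$ is due to Viola \cite{Vio26}.

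\begin{lemma}
\label{lem:levin}
There is a constant $A$ for which the following holds. Suppose that $\Cor_s(f,H)\le\rho$, and that $t,s'$ are positive integers with $Ats'\le s$. Let $c_j\coloneqq\Cor_{s'}(f^{\oplus j},H^j)$. Then $c_j\le\rho c_{j-1}+t^{-1/2}$ for $j\ge2$, and $c_2\le\rho w+2e^{-tw^2/8}$ for every $w\ge2\rho$.
\end{lemma}

\begin{proof}
Let $C$ attain $c_j$, and put $h(x)\coloneqq\E_{y\sim H^{j-1}}[C(x,y)f^{\oplus(j-1)}(y)]$. Then $|h|\le c_{j-1}$ and $\E[hf]=c_j$. Let $Y(x)$ be the empirical version of $h(x)$ on $t$ independent samples $y$. Once the samples are fixed, each function $\sgn(Y(x)-\theta)$ has a circuit of size $O(ts')$, which is at most $s$ if $A$ is large. So \eqref{eq:clip} gives, for every $w\ge0$,
\[
c_j\le\rho w+\max_x\big|h(x)-\E[\clip_w(Y(x))]\big|.
\]
If $w=c_{j-1}$, then clipping does not move $Y(x)$ away from $h(x)$, and the last term is at most $\max_x\E|Y(x)-h(x)|\le t^{-1/2}$. If $j=2$ and $w\ge2\rho$, then $|h|\le w/2$. Since $\E Y(x)=h(x)$ and $|Y|\le1$, the last term is at most $\max_x\Pr[|Y(x)|>w]\le2e^{-tw^2/8}$.
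\end{proof}

The first inequality gives $c_k\le\rho^k+k/\sqrt t$, and taking $t=\lceil k^2/\gamma^2\rceil$ proves \Cref{thm:yao}. For $4\rho^2\le\gamma\le\rho$, take $w=\gamma/(2\rho)$ and $t=\lceil32(\rho/\gamma)^2\ln(4/\gamma)\rceil$ in the second. This gives $c_2\le\gamma$ for $s'=\Omega\big((\gamma/\rho)^2s/\log(1/\gamma)\big)$, which matches \Cref{thm:two} up to logarithmic factors.

\end{document}
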